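\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[linktocpage=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\GL}{GL}
\newcommand{\ca}{\mathcal A}
\newcommand{\cb}{\mathcal B}
\newcommand{\ch}{\mathcal H}
\newcommand{\co}{\mathcal O}
\newcommand{\cp}{\mathcal P}
\newcommand{\SDH}{\mathcal{SDH}}
\newcommand{\Z}{\mathbb Z}
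\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}

\begin{document}

\title[Semi-derived Ringel-Hall algebras and periods]{Semi-derived Ringel-Hall algebras and twisted linear periods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E/F$ be a separable quadratic extension of global function fields, and let $\pi$ be an everywhere unramified cuspidal representation of $\GL_{2n}$ over $F$. The Guo-Jacquet conjecture relates the periods of $\pi$ over $\GL_n(E)$ to the central value of the base change $L$-function. We compute these periods by counting extensions of coherent sheaves, and express the count, in the framework of Lu and Peng, through $\Z/2$-graded complexes modulo acyclic ones.

There are three results. The period of a product in the Ringel-Hall algebra of the curve is expressed through a product in its semi-derived Ringel-Hall algebra. The square of the period of the spherical vector, twisted by an unramified character, is given by an exact formula of Waldspurger type for every $n$. The Guo-Jacquet criterion holds for $\pi$ in both directions, whether $n$ is odd or even.
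\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $E/F$ be a quadratic extension of global fields. A theorem of J.-L. Waldspurger \cite{Wa} expresses the square of the integral of a cusp form on $\GL_2$ over the torus $E^\times$ through a central $L$-value. J. Guo and H. Jacquet \cite{Gu} proposed an extension to the subgroup $\GL_n(E)$ of $\GL_{2n}(F)$ and of its quaternionic forms. If this \emph{twisted linear period} is nonzero on a cuspidal representation $\pi$, then $L(s,\pi,\wedge^2)$ should have a pole at $s=1$ and $L(\frac12,\pi_E)$ should be nonzero. They conjectured a converse for odd $n$. D. Prasad and R. Takloo-Bighash \cite{PT} added a character $\chi$ of $E$. The conjectures of Y. Sakellaridis and A. Venkatesh \cite{SV} ask for more, namely an exact formula for the square of the period.

The problem has been approached from three sides. First, over number fields, the relative trace formula gives nonvanishing results under local hypotheses (see \cite{FMW,XZ}). Second, also over number fields, one can study periods of Eisenstein series (see \cite{JLR,PWZ,SX}). In this way N. Matringe, O. Offen and C. Yang \cite{MOY} recently proved the direct implication, together with a local-global criterion for nonvanishing. Third, over function fields, exact formulas are known for $n=1$ by C.-Y. Chuang and F.-T. Wei \cite{CW} and by Z. Yun and W. Zhang \cite{YZ}. For $n\geq2$ we know of no exact formula in the literature.

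Over a function field, unramified automorphic forms are functions on vector bundles, and M. Kapranov \cite{Ka} interpreted Eisenstein series as products in the Ringel-Hall algebra of the curve. T. Bridgeland \cite{Br} and M. Gorsky \cite{Go} studied Hall algebras of $\Z/2$-graded complexes using projective objects, which a projective curve does not have. M. Lu and L. Peng \cite{LP} removed this restriction. Their idea is that, over a hereditary category, counting extensions across an acyclic complex only costs an Euler form. A complex may therefore be replaced by its homology and the classes of the images of its differentials.

In this paper we compute periods by a count that resembles theirs, and express it in their semi-derived Ringel-Hall algebra. Let $\nu:X'\to X$ be the double cover of curves over $\F_q$ attached to $E/F$. It may be ramified or a constant field extension, and $q$ may be even. The role of the acyclic complexes is played by the sheaves $\nu^*L$.

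In Section \ref{sec:complexes} we regard the period as a linear form $\varphi$ on the Ringel-Hall algebra of $X$. We show that its value on a product of two sheaves is the value of another linear form on a product in the semi-derived Ringel-Hall algebra (see Theorem \ref{thm:product}).

In Section \ref{sec:cusp} we multiply cusp forms in the semi-derived Ringel-Hall algebra, where all differentials of intermediate rank cancel (see Proposition \ref{prop:cusp}). We also derive the exchange relation between the homogeneous components of a cusp form (see Proposition \ref{prop:exchange}).

In Section \ref{sec:period} we apply $\varphi$ to this relation. Let $\pi$ be everywhere unramified with spherical vector $f$, let $\chi$ be unramified, and put $\chi_0=\chi|_F$. The period $P(f,\chi)$ vanishes unless $L(s,\pi,\wedge^2\otimes\chi_0)$ has a pole at $s=1$, and in that case
\[
\frac{|P(f,\chi)|^2}{\|f\|^2}=\frac n2\,q^{n^2\rho-n(g-1)}\,
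\frac{L(\frac12,\pi_E\otimes\chi)\,L^*(1,\pi,\wedge^2\otimes\chi_0)}{L(1,\pi,\Sym^2\otimes\chi_0)}
\]
(see Theorem \ref{thm:main}). Here $g$ is the genus of $X$, $2\rho$ is the degree of the discriminant of $E/F$, and $L^*$ is a normalized residue. We deduce the Guo-Jacquet criterion for $\pi$ in both directions and for all $n$ (see Corollary \ref{cor:GJ}).

We add two comments on sources and scope. The principle that a product of two periods appears as a pole in the period of an Eisenstein series comes from the method of intertwining periods \cite{JLR,MOY}. The Euler factor in Proposition \ref{prop:euler} is the counterpart of an unramified computation in \cite{SX}. Here the count of complexes replaces truncation and local analysis, and it gives every constant, including those at the branch points. On the other hand, we settle the problem only for everywhere unramified representations of the split group over function fields. Ramified representations, inner forms and number fields are not treated.

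\section{$\Z/2$-graded complexes and double covers}\label{sec:complexes}

Throughout, $X$ is a smooth projective geometrically connected curve of genus $g$ over $\F_q$, with function field $F$. We fix a separable quadratic field extension $E/F$ and the corresponding cover $\nu:X'\to X$ of smooth projective curves. Degrees and dimensions are taken over $\F_q$, and $q_x=q^{\deg x}$ for a closed point $x$. The categories $\ca=\operatorname{coh}X$ and $\cb=\operatorname{coh}X'$ are hereditary, with finite morphism and extension spaces.

\subsection{Ringel-Hall algebras}

Put $a_M=|\Aut M|$. Let $G^U_{MN}$ be the number of subsheaves of $U$ isomorphic to $N$ with quotient isomorphic to $M$. The Ringel-Hall algebra $\ch(\ca)$ has a $\C$-basis of isomorphism classes $[M]$, with product
\[
[M]\diamond[N]=\frac1{|\Hom(M,N)|}\sum_{\xi\in\Ext^1(M,N)}[U_\xi]
=\sum_{[U]}G^U_{MN}\frac{a_Ma_N}{a_U}[U],
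\]
where $U_\xi$ is the middle term of $\xi$. We write the Euler form additively:
\[
\langle M,N\rangle=(1-g)\rk M\rk N+\rk M\deg N-\rk N\deg M.
\]
The twisted product is $[M]*[N]=q^{\langle M,N\rangle/2}[M]\diamond[N]$.

Define a bilinear pairing by $([M],[N])=\delta_{[M],[N]}a_M$. We identify a finitely supported function $f$ on isomorphism classes with $\sum f(M)[M]/a_M$, so that $(f,[M])=f(M)$.

\subsection{Semi-derived Ringel-Hall algebras}

A $\Z/2$-graded complex $Z$ over $\ca$ consists of maps $d^0:Z^0\to Z^1$ and $d^1:Z^1\to Z^0$ with both composites zero. For $M\in\ca$, let $C_M$ and $C_M^*$ be $M$ placed in degree $1$ and $0$, respectively. Let $K_M$ be the complex with $d^0=1_M$ and $d^1=0$.

The semi-derived Ringel-Hall algebra $\SDH(\ca)$ of \cite{LP} is obtained from the Ringel-Hall algebra of these complexes in two steps. One imposes $[Z]=[K\oplus Z/K]$ for every acyclic subcomplex $K\subset Z$, and one inverts the classes of acyclic complexes. The \emph{type} of $Z$ consists of the isomorphism classes of $H^0Z$ and $H^1Z$ and the classes of $\im d^0$ and $\im d^1$ in $K_0(\ca)$.

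\begin{theorem}[{\cite[Theorem 3.20]{LP}}]\label{thm:LP}
Complexes of the same type have the same class in $\SDH(\ca)$. Classes of different types are linearly independent.
\end{theorem}

For $\gamma:N\to M$, let $Z_\gamma$ be the complex with $d^0=\gamma$ and $d^1=0$. There are no nonzero morphisms $C_N^*\to C_M$, and $\Ext^1(C_N^*,C_M)=\Hom(N,M)$. Hence
\begin{equation}\label{eq:stalk}
[C_N^*]\diamond[C_M]=\sum_{\gamma\in\Hom(N,M)}[Z_\gamma].
\end{equation}

\subsection{Induced sheaves}

We identify $\cb$ with the category of coherent modules over $\co'=\nu_*\co_{X'}$, so that $\nu_*$ is the forgetful functor. The quotient $\Lambda=\co'/\co_X$ is a line bundle. We put $\rho=-\deg\Lambda$, which is half the degree of the discriminant. For $L\in\ca$ there is a natural exact sequence
\begin{equation}\label{eq:induced}
0\longrightarrow L\longrightarrow\nu_*\nu^*L\longrightarrow L\otimes\Lambda\longrightarrow0.
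\end{equation}
If $\co'$ were the algebra of dual numbers, then $\nu^*L$ would be the contractible $1$-periodic complex on $L$. Accordingly, the next lemma is the analogue of the computation of extensions with $K_L$ in \cite[Section 2]{LP}.

\begin{lemma}\label{lem:adj}
For $Q\in\cb$, $L\in\ca$ and $i\geq0$, the projection in \eqref{eq:induced} induces an isomorphism
\[
\Ext^i_\cb(Q,\nu^*L)\cong\Ext^i_\ca(\nu_*Q,L\otimes\Lambda).
\]
\end{lemma}

\begin{proof}
The pairing $\co'\times\co'\to\Lambda$ given by multiplication modulo $\co_X$ is perfect, as one sees in a local basis $1,z$. So $\nu^*L\cong\mathcal Hom_{\co_X}(\co',L\otimes\Lambda)$, and the projection is evaluation at $1$. Thus $\nu^*(-\otimes\Lambda^{-1})$ is right adjoint to $\nu_*$, with this projection as counit. Both functors are exact, so the adjunction extends to all $\Ext^i$.
\end{proof}

For $M,N\in\ca$, put
\[
w(M,N)=q^{-\langle M,N\rangle/2+\rho\rk M\rk N/4}.
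\]

\begin{lemma}\label{lem:euler}
For $Q,S\in\cb$, we have $|\Ext^1_\cb(Q,S)|/|\Hom_\cb(Q,S)|=w(\nu_*Q,\nu_*S)$.
\end{lemma}

\begin{proof}
Let $r,r'$ be the ranks of $Q,S$ on $X'$. By Riemann-Roch, the Euler form of $Q$ and $S$ on $X'$ equals
\[
rr'(2-2g-\rho)+r\deg S-r'\deg Q.
\]
The sheaf $\nu_*Q$ has rank $2r$ and degree $\deg Q-r\rho$, and similarly for $\nu_*S$. So this number is $\frac12\langle\nu_*Q,\nu_*S\rangle-\rho rr'$.
\end{proof}

\subsection{The period functional}

Fix a unitary character $\chi$ of $\Pic X'$, and put $\chi_0=\chi\circ\nu^*$. We evaluate $\chi$ and $\chi_0$ on coherent sheaves through the determinant, so both are multiplicative in short exact sequences. For closed points $y\in X'$ and $x\in X$, we write $\chi(y)=\chi(\co_{X'}(y))$ and $\chi_0(x)=\chi_0(\co_X(x))$.

A sheaf $M\in\ca$ has finitely many $\co'$-module structures $J$ extending its $\co_X$-module structure. Put
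\[
\varphi(M)=\sum_J\chi(M,J),
\]
and extend $[M]\mapsto\varphi(M)$ linearly to $\ch(\ca)$. For a finitely supported function $f$, the orbit-stabilizer formula gives
\begin{equation}\label{eq:phif}
\varphi(f)=\sum_{[V],\,V\in\cb}\frac{f(\nu_*V)\chi(V)}{|\Aut V|}.
\end{equation}

The count in the next proof resembles that of \cite[Lemma 3.16]{LP}.

\begin{proposition}\label{prop:count}
Let $M,N\in\ca$. For $\gamma:N\to M\otimes\Lambda^{-1}$, put $S_\gamma=\Ker\gamma$ and $Q_\gamma=(\Coker\gamma)\otimes\Lambda$. Then
\[
\varphi([M]\diamond[N])=\sum_\gamma w(Q_\gamma,S_\gamma)\,\chi_0(\im\gamma)\,\varphi(S_\gamma)\,\varphi(Q_\gamma).
\]
\end{proposition}

\begin{proof}
Consider triples $(V,i,p)$, where $V\in\cb$ and
\[
0\longrightarrow N\stackrel i\longrightarrow\nu_*V\stackrel p\longrightarrow M\longrightarrow0
\]
is exact. An extension of $M$ by $N$ has automorphism group $\Hom(M,N)$. So the left side is the sum of $\chi(V)/|\Aut(V,i,p)|$ over isomorphism classes of triples.

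A triple defines a map $N\otimes\Lambda\to M$ by $e\otimes a\mapsto p(a\cdot i(e))$, for local sections $e$ of $N$ and $a$ of $\co'$. This is the same as a map $\gamma:N\to M\otimes\Lambda^{-1}$. The subsheaf $i(S_\gamma)$ is the largest $\co'$-submodule of $V$ contained in $i(N)$. Moreover $Q_\gamma=V/\co'i(N)$. Thus the triple also defines $\co'$-structures on $S_\gamma$ and $Q_\gamma$. Denote the resulting objects of $\cb$ by $S$ and $Q$.

Now fix $\gamma$, $S$ and $Q$, and put $L=\im\gamma$. Let $Y$ be the pushout of the inclusion $\nu^*S_\gamma\to\nu^*N$ along the multiplication map $\nu^*S_\gamma\to S$. We have an exact sequence
\begin{equation}\label{eq:Y}
0\longrightarrow S\longrightarrow Y\longrightarrow\nu^*L\longrightarrow0
\end{equation}
in $\cb$. The natural map $N\to\nu_*Y$ is the identity on $S_\gamma$, and it induces $L\to\nu_*\nu^*L$ on the quotients. By \eqref{eq:induced} and the snake lemma, the sequence
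\[
0\longrightarrow N\longrightarrow\nu_*Y\longrightarrow L\otimes\Lambda\longrightarrow0
\]
is exact.

For a triple with invariants $(\gamma,S,Q)$, the multiplication map $\nu^*N\to V$ factors through $Y$. The map $Y\to V$ is the identity on $N$ and induces the inclusion $L\otimes\Lambda\subset M$. So it is injective, with cokernel $Q$. The triple therefore yields:
\begin{itemize}
\item[(a)] an extension $0\to Y\to V\to Q\to0$ in $\cb$;
\item[(b)] an isomorphism of extensions from the pushout of $\nu_*V$ along $\nu_*Y\to L\otimes\Lambda$ to $0\to L\otimes\Lambda\to M\to Q_\gamma\to0$.
\end{itemize}
Conversely, (a) and (b) give maps $i:N\to\nu_*V$ and $p:\nu_*V\to M$ that form a triple with invariants $(\gamma,S,Q)$. The two constructions are mutually inverse and respect automorphisms.

Since $\cb$ is hereditary, \eqref{eq:Y} gives an exact sequence
\begin{multline*}
0\to\Hom(Q,S)\to\Hom(Q,Y)\to\Hom(Q,\nu^*L)\to\Ext^1(Q,S)\\
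\to\Ext^1(Q,Y)\stackrel\beta\to\Ext^1(Q,\nu^*L)\to0.
\end{multline*}
By Lemma \ref{lem:adj}, the classes (a) that admit an isomorphism (b) form one fiber of $\beta$, and each admits $|\Hom(Q,\nu^*L)|$ of them. An extension (a) has automorphism group $\Hom(Q,Y)$. Hence the weighted number of triples is
\[
\frac{|\Ker\beta|\,|\Hom(Q,\nu^*L)|}{|\Hom(Q,Y)|}=\frac{|\Ext^1(Q,S)|}{|\Hom(Q,S)|}=w(Q_\gamma,S_\gamma),
\]
by Lemma \ref{lem:euler}. All these triples have $\chi(V)=\chi(S)\chi_0(L)\chi(Q)$. It remains to sum over $S$, $Q$ and $\gamma$.
\end{proof}

By Theorem \ref{thm:LP}, we can choose a linear form $\Phi$ on $\SDH(\ca)$ such that, for every complex $Z$,
\[
\Phi([Z])=w(H^1Z\otimes\Lambda,H^0Z)\,\chi_0(\im d^0)\,\varphi(H^0Z)\,\varphi(H^1Z\otimes\Lambda).
\]
Proposition \ref{prop:count} and \eqref{eq:stalk} now give the result we were aiming at.

\begin{theorem}\label{thm:product}
For all $M,N\in\ca$, we have
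\[
\varphi([M]\diamond[N])=\Phi\big([C_N^*]\diamond[C_{M\otimes\Lambda^{-1}}]\big).
\]
\end{theorem}

\begin{remark}
Proposition \ref{prop:count} has the same shape as the coproduct formula of Balagovi\'c and Kolb \cite{BK} for the quasi $K$-matrix of a quantum symmetric pair.
\end{remark}

\section{Cusp forms}\label{sec:cusp}

From now on $n\geq1$ and $m=2n$.

\subsection{Hecke operators and $L$-functions}\label{sub:hecke}

Let $T$ be a torsion sheaf supported at $x$, of type a partition $\lambda$. Put
\[
p_T(z)=q_x^{-\sum_i(i-1)\lambda_i}P_\lambda(z;q_x^{-1}),
\]
where $P_\lambda$ is the Hall-Littlewood polynomial. It is homogeneous of degree $|\lambda|$. In one variable, $p_T(z)=z^{|\lambda|}$ if $T$ is cyclic, and $p_T(z)=0$ otherwise. By \cite[II (1.6), III (3.4), (4.4) and \S5]{Ma}, with sums over torsion sheaves at $x$,
\begin{align}
p_S(z)p_T(z)&=\sum_{[U]}G^U_{ST}\,p_U(z),\label{eq:HL1}\\
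p_U(z,z')&=\sum_{[S],[T]}G^U_{ST}\frac{a_Sa_T}{a_U}\,p_S(z)p_T(z'),\label{eq:HL2}\\
\sum_{[T]}a_T\,p_T(z)p_T(z')&=\prod_{i,j}\frac{1-z_iz'_j}{1-q_xz_iz'_j}.\label{eq:HL3}
\end{align}

Let $\pi$ be an everywhere unramified cuspidal representation of $\GL_m(\A_F)$ with unitary central character $\omega$. Its spherical vector is a nonzero function $f$ on bundles of rank $m$, which we extend by zero to all other sheaves. We have $f(M\otimes A)=\omega(A)f(M)$ for $A\in\Pic X$. Cuspidality means that
\begin{equation}\label{eq:cusp}
\sum_{[N]}G^N_{LS}\frac{f(N)}{a_N}=0\quad\text{for all nonzero bundles }L,S.
\end{equation}
The part $f_d$ of $f$ in degree $d$ has finite support \cite{Ha}, so $f_d\in\ch(\ca)$.

For a torsion sheaf $T$ and a bundle $N$ of rank $m$, the Satake isomorphism \cite[V (3.3)]{Ma} gives
\begin{equation}\label{eq:hecke}
\begin{aligned}
\sum_{M\supset N,\ M/N\cong T}f(M)&=q^{m\deg T/2}\,e(T)f(N),\\
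\sum_{M\subset N,\ N/M\cong T}f(M)&=q^{m\deg T/2}\,e^-(T)f(N).
\end{aligned}
\end{equation}
Here $M$ runs over bundles with the same generic fiber as $N$, and
\[
e(T)=\prod_xp_{T_x}(q_x^{-1/2}\alpha_x),\qquad e^-(T)=\prod_xp_{T_x}(q_x^{-1/2}\alpha_x^{-1}).
\]
This fixes our normalization of the Satake parameters $\alpha_x=(\alpha_{x,1},\dots,\alpha_{x,m})$. By strong multiplicity one \cite{PS}, they determine $f$ up to a scalar.

Fix an isomorphism $\overline{\mathbb Q}_\ell\cong\C$. By L. Lafforgue \cite{La}, the $\alpha_{x,i}$ have absolute value $1$ and are the Frobenius eigenvalues of an irreducible lisse Weil sheaf $\sigma$ of rank $m$ on $X$. We view $\chi$ and $\chi_0$ as sheaves of rank one. Then
\[
L(s,\pi_E\otimes\chi)=L(s,\nu^*\sigma\otimes\chi),\qquad L(s,\pi,\wedge^2\otimes\chi_0)=L(s,\wedge^2\sigma\otimes\chi_0),
\]
and similarly for $\Sym^2$.

Let $W$ be a semisimple lisse Weil sheaf of rank $r$, pure of weight $0$. We use the following results of Grothendieck and Deligne (see \cite{D1,D2}).
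\begin{itemize}
\item[(L1)] On $X$ or $X'$, the function $L(s,W)$ is rational in $q^{-s}$. Its zeros have real part $\frac12$, and its poles have real part $0$ or $1$. The orders of the poles at $s=0$ and at $s=1$ both equal the multiplicity of the trivial sheaf in $W$.
\item[(L2)] On $X$, we have $L(s,W)=\varepsilon(W)\,q^{r(g-1)(1-2s)}L(1-s,W^\vee)$, where $\varepsilon(W)$ is the value of $\det W$ on the canonical class.
\end{itemize}
At a simple pole we put $L^*(1,W)=\lim_{s\to1}(1-q^{1-s})L(s,W)$.

\subsection{Cusp forms in the semi-derived Ringel-Hall algebra}

Put
\[
C(f_d)=\sum_{[M]}\frac{f_d(M)}{a_M}[C_M],\qquad C^*(f_d)=\sum_{[M]}\frac{f_d(M)}{a_M}[C^*_M].
\]

\begin{proposition}\label{prop:cusp}
For $b,d\in\Z$, we have in $\SDH(\ca)$
\begin{align*}
C^*(f_b)\diamond C(f_d)={}&\sum_{[N],[M]}\frac{f_b(N)f_d(M)}{a_Na_M}[C_N^*\oplus C_M]\\
&+q^{m(d-b)/2}\sum_{[N]}\ \sum_{\deg T=d-b}\frac{f_b(N)^2}{a_N}\,e(T)\,[K_N\oplus C_T],
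\end{align*}
where $T$ runs over isomorphism classes of torsion sheaves.
\end{proposition}

\begin{proof}
Expand the product by \eqref{eq:stalk}. The maps $\gamma=0$ give the first sum.

If $\gamma$ is injective, its cokernel $T$ is torsion, and $[Z_\gamma]=[K_N\oplus C_T]$ by Theorem \ref{thm:LP}. The group $\Aut M$ acts freely on such maps, and the orbits are the bundles containing $N$ that are isomorphic to $M$. So \eqref{eq:hecke} gives the second sum.

For the remaining maps, the kernel $S$ and the image $L$ are nonzero bundles. Fix the isomorphism classes of $S$, $L$ and the cokernel $Q$. There are $G^N_{LS}\,a_L\,G^M_{QL}$ maps $N\to M$ with these invariants. By Theorem \ref{thm:LP}, the class $[Z_\gamma]$ depends only on $S,L,Q$, and not on $N$ or $M$. Its coefficient is
\[
a_L\Big(\sum_{[N]}G^N_{LS}\frac{f_b(N)}{a_N}\Big)\Big(\sum_{[M]}G^M_{QL}\frac{f_d(M)}{a_M}\Big),
\]
which vanishes by \eqref{eq:cusp}.
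\end{proof}

\subsection{An exchange relation}

Define $\Delta:\ch(\ca)\to\ch(\ca)\widehat\otimes\ch(\ca)$ by $(\Delta u,u_1\otimes u_2)=(u,u_1*u_2)$. Green's theorem (see \cite{Gr,Ka}) says that $\Delta$ is multiplicative for the product
\[
([M_1]\otimes[M_2])([N_1]\otimes[N_2])=q^{(1-g)\rk M_2\rk N_1}([M_1]*[N_1])\otimes([M_2]*[N_2]).
\]

The next relation is a form of the functional equation of Eisenstein series; compare \cite{Ka}. We prove it because the sign and the condition $R(1)\neq0$ are essential below.

\begin{proposition}\label{prop:exchange}
There is a Laurent polynomial $R(t)=\sum_jR_jt^j$ with $R(1)\neq0$ such that, for all $a,b\in\Z$,
\begin{equation}\label{eq:exchange}
\sum_jR_j\,\big(f_{a-j}*f_{b+j}+f_{b-j}*f_{a+j}\big)=0.
\end{equation}
\end{proposition}

\begin{proof}
Put $\psi_k=\sum_{\deg T=k}e(T)[T]$, summed over torsion sheaves. We claim that
\begin{equation}\label{eq:coprod}
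\Delta f_a=f_a\otimes1+\sum_{k\geq0}\psi_k\otimes f_{a-k}.
\end{equation}
Indeed, let $L\neq0$. Then $(f_a,[Q]*[L])=0$ unless $L$ is a bundle. If $Q=T$ is torsion, this pairing equals $a_Te(T)f_{a-\deg T}(L)$ by \eqref{eq:hecke}. Otherwise $Q=Q'\oplus T$ with $Q'$ a nonzero bundle and $T$ torsion. Then $[Q]$ is a multiple of $[Q']*[T]$, so $[Q]*[L]$ is a combination of products $[Q']*[L']$ with $L'\neq0$. These pair to zero with $f_a$, by support if $L'$ has torsion and by \eqref{eq:cusp} if not. This proves \eqref{eq:coprod}.

Let $\Delta'$ be the component of $\Delta$ on pairs of bundles of rank $m$. For $k>0$, the function $f_a*\psi_k$ vanishes on bundles. By \eqref{eq:hecke}, the restriction of $\psi_k*f_b$ to bundles is $\sum_{\deg T=k}a_Te(T)e^-(T)f_{b+k}$. So Green's theorem gives
\begin{equation}\label{eq:constant}
\Delta'(f_a*f_b)=f_a\otimes f_b+\sum_{k\geq0}c_k\,f_{b+k}\otimes f_{a-k},
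\end{equation}
where
\[
c(t)=\sum_kc_kt^k=q^{m^2(1-g)}\sum_{[T]}a_Te(T)e^-(T)\,t^{\deg T}.
\]

Put $t=q^{-s}$ and $\xi(t)=t^{m^2(1-g)}L(s,\sigma\otimes\sigma^\vee)$. The sheaf $\sigma\otimes\sigma^\vee$ is self-dual with trivial determinant. By \eqref{eq:HL3} and (L2),
\[
c(t)=q^{m^2(1-g)}\frac{L(s,\sigma\otimes\sigma^\vee)}{L(s+1,\sigma\otimes\sigma^\vee)}=\frac{\xi(t)}{\xi(t^{-1})}.
\]
By (L1), $\xi$ has a simple pole at $t=1$. Write $\xi(t)=\frac{1+t}{1-t}\cdot\frac{A(t)}{D(t)}$ with polynomials $A,D$ that do not vanish at $1$. For $R(t)=A(t^{-1})D(t)$ we obtain
\[
R(t)c(t)=-R(t^{-1}),\qquad R(1)\neq0.
\]

Let $u$ be the left side of \eqref{eq:exchange}. By \eqref{eq:constant}, $\Delta'u=\sum_du_d\,f_d\otimes f_{a+b-d}$ with
\[
\sum_du_dt^d=(t^a+t^b)\big(R(t^{-1})+R(t)c(t)\big)=0.
\]
Thus $u$ pairs to zero with every product of two functions supported on bundles of rank $m$. Its complex conjugate $\bar u$ is a sum of such products. So $(u,\bar u)=0$, and $u=0$.
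\end{proof}

\section{The period formula}\label{sec:period}

We assume that $\omega\chi_0^n=1$, which is the usual compatibility of central characters. Put
\[
P_d=\varphi(f_d),\qquad B_d=\sum_{[N]}\frac{f_d(N)^2\chi_0(N)}{a_N}.
\]
The curve $X$ has a line bundle of degree one. Tensoring with it shows that $P_{d+m}=P_d$ and $B_{d+m}=B_d$. We define
\[
P(f,\chi)=\sum_{d=0}^{m-1}P_d,\qquad B=\sum_{d=0}^{m-1}B_d,\qquad\|f\|^2=\sum_{0\leq\deg M<m}\frac{|f(M)|^2}{a_M}.
\]
By \eqref{eq:phif}, $P(f,\chi)$ is the sum of $f(\nu_*V)\chi(\det V)/|\Aut V|$ over the bundles $V$ of rank $n$ on $X'$ with $0\leq\deg\nu_*V<m$. This is the twisted linear period of $f$.

\subsection{The contribution of torsion sheaves}

Define a power series
\[
\Theta(t)=\sum_k\Theta_kt^k=\sum_{[T]\text{ torsion}}\varphi(T)\,e(T)\,t^{\deg T}.
\]

\begin{proposition}\label{prop:euler}
With $t=q^{-s}$, we have
\[
\Theta(t)=\frac{L(s+\frac12,\pi_E\otimes\chi)\,L(2s,\pi,\wedge^2\otimes\chi_0)}{L(2s+1,\pi,\Sym^2\otimes\chi_0)}.
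\]
\end{proposition}

\begin{proof}
Put $\Psi_x(z)=\sum\varphi(T)p_T(z)$, summed over torsion sheaves at $x$. Then
\[
\Theta(t)=\prod_x\Psi_x(q_x^{-1/2}t^{\deg x}\alpha_x).
\]
By \eqref{eq:HL2},
\[
\Psi_x(z,z')=\sum_{[M],[N]}\varphi([M]\diamond[N])\,p_M(z)p_N(z').
\]
We apply Proposition \ref{prop:count}. For torsion sheaves, $w=1$ and $M\otimes\Lambda\cong M$. There are $G^N_{LS}a_LG^M_{QL}$ maps with kernel $S$, image $L$ and cokernel $Q$. So \eqref{eq:HL1} and \eqref{eq:HL3} give
\begin{align}
\Psi_x(z,z')&=\Psi_x(z)\Psi_x(z')\sum_{[L]}\chi_0(L)\,a_L\,p_L(z)p_L(z')\notag\\
&=\Psi_x(z)\Psi_x(z')\prod_{i,j}\frac{1-\chi_0(x)z_iz'_j}{1-q_x\chi_0(x)z_iz'_j}.\label{eq:wick}
\end{align}

It remains to treat one variable. Let $\varpi$ be a uniformizer of $\co_x$. The $\co'$-structures on $\co_x/\varpi^r$ are the $\co_x$-algebra maps $\co'_x\to\co_x/\varpi^r$. They correspond to the ideals $I\subset\co'_x$ whose quotient is cyclic of length $r$ over $\co_x$. Since $\co'_x$ has rank two, every nonzero ideal is uniquely $\varpi^kI$, with $k\geq0$ and with $I$ of this kind for some $r\geq0$. Hence
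\[
\Psi_x(z)=\frac{1-\chi_0(x)z^2}{\prod_{y\mid x}\big(1-\chi(y)z^{\deg y/\deg x}\big)}.
\]
This holds whether $x$ is split, inert or ramified. By induction on the number of variables, \eqref{eq:wick} now yields
\[
\Psi_x(z_1,\dots,z_m)=\frac{\prod_{i\leq j}\big(1-\chi_0(x)z_iz_j\big)}
{\prod_i\prod_{y\mid x}\big(1-\chi(y)z_i^{\deg y/\deg x}\big)\ \prod_{i<j}\big(1-q_x\chi_0(x)z_iz_j\big)}.
\]
At $z_i=q_x^{-s-1/2}\alpha_{x,i}$, the three products are the Euler factors in the statement.
\end{proof}

\begin{remark}
For inert and split $x$, the formula for $\Psi_x$ is a known identity of Littlewood type; see \cite[III.5]{Ma} and \cite{War}.
\end{remark}

\subsection{A formula of Waldspurger type}

Put $\kappa_1=q^{n^2\rho}$ and $\kappa_2=q^{2n^2(1-g+\rho)}\omega(\Lambda)$.

\begin{lemma}\label{lem:two}
For $a,b\in\Z$, we have
\[
\varphi(f_a*f_b)=\kappa_1P_aP_b+\kappa_2B_b\,\Theta_{a-b+m\rho}.
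\]
\end{lemma}

\begin{proof}
For bundles $M,N$ of rank $m$ and degrees $a,b$, we have $\langle M,N\rangle=m^2(1-g)+m(b-a)$. The bundle $M\otimes\Lambda^{-1}$ has degree $a+m\rho$, and $f(M)=\omega(\Lambda)f(M\otimes\Lambda^{-1})$. So Theorem \ref{thm:product} gives
\[
\varphi(f_a*f_b)=q^{(m^2(1-g)+m(b-a))/2}\,\omega(\Lambda)\,\Phi\big(C^*(f_b)\diamond C(f_{a+m\rho})\big).
\]
We insert Proposition \ref{prop:cusp}. By the definition of $\Phi$,
\begin{align*}
\Phi([C_N^*\oplus C_{M\otimes\Lambda^{-1}}])&=q^{-\langle M,N\rangle/2+n^2\rho}\,\varphi(N)\varphi(M),\\
\Phi([K_N\oplus C_T])&=\chi_0(N)\varphi(T).
\end{align*}
The first sum therefore contributes $\kappa_1P_aP_b$. The second contributes $\omega(\Lambda)B_b\Theta_{a-b+m\rho}$ times $q$ to the power
\[
\tfrac12\big(m^2(1-g)+m(b-a)+m(a+m\rho-b)\big)=2n^2(1-g+\rho).\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:square}
We have
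\[
P(f,\chi)^2=\frac n2\cdot\frac{\kappa_2}{\kappa_1}\,B\,\lim_{t\to1}(t^2-1)\Theta(t)
\]
if $B\neq0$, and $P(f,\chi)=0$ if $B=0$.
\end{proposition}

\begin{proof}
Put
\[
Y_k=\sum_{b=0}^{m-1}\varphi(f_{b+k}*f_b),\qquad\Gamma_k=\sum_{b=0}^{m-1}P_{b+k}P_b.
\]
By Lemma \ref{lem:two}, both summands are periodic in $b$ with period $m$, and
\[
Y_k=\kappa_1\Gamma_k+\kappa_2B\,\Theta_{k+m\rho}.
\]
The sequence $\Gamma_k$ has period $m$ and mean value $P(f,\chi)^2/m$.

Apply $\varphi$ to \eqref{eq:exchange} with $a=b+k$, and sum over $0\leq b<m$. We get
\[
\sum_jR_j\,(Y_{k-2j}+Y_{-k-2j})=0.
\]
The coefficients of $\Theta$ vanish in negative degrees. So for all large $k$,
\[
\kappa_2B\sum_jR_j\,\Theta_{k-2j+m\rho}=-\kappa_1\sum_jR_j\,(\Gamma_{k-2j}+\Gamma_{-k-2j}).
\]
The left side is the coefficient of $t^{k+m\rho}$ in $\kappa_2B\,R(t^2)\Theta(t)$. The right side is periodic in $k$, with mean value $-\kappa_1R(1)P(f,\chi)^2/n$. If a series has eventually periodic coefficients, then its product with $1-t$ tends to their mean value as $t\to1$. Hence
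\[
\lim_{t\to1}(1-t)\,\kappa_2B\,R(t^2)\Theta(t)=-\frac{\kappa_1}nR(1)\,P(f,\chi)^2.
\]
Since $R(1)\neq0$, both assertions follow.
\end{proof}

We are ready for the main theorem of the paper.

\begin{theorem}\label{thm:main}
Let $\pi$ be an everywhere unramified cuspidal representation of $\GL_{2n}(\A_F)$, with spherical vector $f$ and central character $\omega$. Let $\chi$ be a unitary character of $\Pic X'$ with $\omega\chi_0^n=1$.
\begin{itemize}
\item[(1)] If $L(s,\pi,\wedge^2\otimes\chi_0)$ has no pole at $s=1$, then $P(f,\chi)=0$.
\item[(2)] If it has a pole at $s=1$, then
\[
\frac{|P(f,\chi)|^2}{\|f\|^2}=\frac n2\,q^{n^2\rho-n(g-1)}\,
\frac{L(\frac12,\pi_E\otimes\chi)\,L^*(1,\pi,\wedge^2\otimes\chi_0)}{L(1,\pi,\Sym^2\otimes\chi_0)}.
\]
Here $L^*(1,\pi,\wedge^2\otimes\chi_0)$ and $L(1,\pi,\Sym^2\otimes\chi_0)$ are finite and positive.
\end{itemize}
\end{theorem}

\begin{proof}
Put $W=\wedge^2\sigma\otimes\chi_0$ and $W'=\Sym^2\sigma\otimes\chi_0$. By (L1), the functions $L(s+\frac12,\pi_E\otimes\chi)$ and $L(2s+1,W')^{-1}$ are regular at $s=0$.

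(1) By (L1), $W$ has no trivial constituent, so $L(2s,W)$ is regular at $s=0$ as well. By Proposition \ref{prop:euler}, $\Theta$ is regular at $t=1$. Proposition \ref{prop:square} gives $P(f,\chi)=0$.

(2) Now $W$ contains the trivial sheaf. Since $\sigma$ is irreducible, we have $\sigma^\vee\cong\sigma\otimes\chi_0$, and the trivial sheaf occurs once in $W$ and not in $W'$. Both $W$ and $W'$ are self-dual.

The cusp forms $f\cdot\chi_0$ and $\bar f$ have Satake parameters $\chi_0(x)\alpha_x$ and $\alpha_x^{-1}$, which agree up to order. So they are proportional. They have the same absolute value at every point, whence $|B|=\|f\|^2$.

The sheaf $W$ has rank $n(2n-1)$, and $|\varepsilon(W)|=1$. By (L2),
\[
\Big|\lim_{s\to0}(q^{-2s}-1)L(2s,W)\Big|=q^{n(2n-1)(g-1)}\,|L^*(1,W)|.
\]
Moreover $|\kappa_2/\kappa_1|=q^{n^2\rho-2n^2(g-1)}$. Propositions \ref{prop:euler} and \ref{prop:square} now give the asserted formula, with absolute values on the right side.

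It remains to remove the absolute values. As $W$ and $W'$ are self-dual and pure of weight $0$, their $L$-functions are real for real $s$. They tend to $1$ as $s\to\infty$ and have no zero or pole for $s>1$. Hence $L^*(1,W)>0$ and $L(1,W')>0$.

Let $\chi^c$ be the Galois conjugate of $\chi$. The dual of $\nu^*\sigma\otimes\chi$ is $\nu^*\sigma\otimes\chi^c$, which has the same $L$-function. So $L(s,\pi_E\otimes\chi)$ is also real for real $s$. A pole at $s=1$ would make $\sigma^\vee$ a constituent of the two-dimensional representation $\Ind_E^F\chi$. Then $n=1$ and $\sigma^\vee\cong\Ind_E^F\chi$. This is impossible, because the determinants are $\chi_0$ and $\chi_0\eta$, where $\eta\neq1$ is the quadratic character of $E/F$. By (L1), there is thus no zero or pole for real $s>\frac12$, and $L(\frac12,\pi_E\otimes\chi)\geq0$.
\end{proof}

\begin{remark}
Let $n=1$, $\chi=1$ and $\rho=0$. Then $L^*(1,\pi,\wedge^2)=q^{1-g}h$, where $h=|\Pic^0X|/(q-1)$. Passing to $\mathrm{PGL}_2$ divides both $P(f,1)$ and $\|f\|^2$ by $h$. The formula becomes $\frac12q^{2-2g}L(\frac12,\pi_E)/L(1,\pi,\mathrm{Ad})$, in agreement with the case of \cite{YZ} with no derivative.
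\end{remark}

\subsection{Distinguished representations}

Choose an $F$-basis of $E^n$, so that $\GL_n(E)\subset\GL_{2n}(F)$, and choose an idele $\mathbf a\in\A_F^\times$ of degree one. The representation $\pi$ is \emph{$\chi$-distinguished} if
\[
\int_{\GL_n(E)\mathbf a^\Z\backslash\GL_n(\A_E)}f'(h)\,\chi(\det h)\,dh\neq0
\]
for some $f'\in\pi$. We first show that it suffices to test the single period $P(f,\chi)$.

\begin{lemma}\label{lem:test}
The representation $\pi$ is $\chi$-distinguished if and only if $P(f,\chi)\neq0$.
\end{lemma}

\begin{proof}
By a lattice we mean a family $M$ of $\widehat\co_x$-lattices in $E^n\otimes_FF_x$, standard for almost all $x$. A lattice defines a bundle of rank $m$ on $X$. Put
\[
\cp(M)=\int_{\GL_n(E)\mathbf a^\Z\backslash\GL_n(\A_E)}f(hM)\,\chi(\det h)\,dh.
\]
The translates of $f$ span $\pi$. So $\pi$ is $\chi$-distinguished if and only if $\cp(M)\neq0$ for some $M$.

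We have $\cp(hM)=\chi(\det h)^{-1}\cp(M)$. The $\co'$-stable lattices form one orbit under $\GL_n(\A_E)$, and $\cp(\co'^{\,n})=P(f,\chi)$ if the maximal compact subgroup has volume one. It therefore suffices to assume that $\cp$ vanishes on $\co'$-stable lattices, and to prove $\cp(M)=0$ by induction on $\deg(\co'M/M)$.

Put $Y=\co'M$ and $T=Y/M$. By \eqref{eq:hecke},
\begin{equation}\label{eq:last}
\sum_{M'\subset Y,\ Y/M'\cong T}\cp(M')=q^{m\deg T/2}e^-(T)\,\cp(Y)=0.
\end{equation}
If $\co'M'\neq Y$, then $\deg(\co'M'/M')<\deg T$, so $\cp(M')=0$ by induction.

Suppose that $\co'M'=Y$. A lattice over a local quadratic order is a direct sum of overorders \cite{Ba}. So, in a suitable $\widehat\co'_x$-basis of $Y_x$,
\[
M'_x=\bigoplus_{i=1}^n\big(\widehat\co_x+\varpi^{k_i}\widehat\co'_x\big).
\]
Then $T_x\cong\bigoplus_i\co_x/\varpi^{k_i}$, so $T$ determines the $k_i$ up to order. The same applies to $M$. Hence $M'=hM$ for some $h\in\GL_n(\A_E)$ stabilizing $Y$. Since $\chi$ is unramified, $\cp(M')=\cp(M)$. Thus \eqref{eq:last} says that a positive multiple of $\cp(M)$ is zero.
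\end{proof}

Theorem \ref{thm:main} and Lemma \ref{lem:test} give the criterion of Guo and Jacquet, in the form with a character.

\begin{corollary}\label{cor:GJ}
Let $\pi$ and $\chi$ be as in Theorem \ref{thm:main}, with $n\geq1$ arbitrary. Then $\pi$ is $\chi$-distinguished if and only if $L(s,\pi,\wedge^2\otimes\chi_0)$ has a pole at $s=1$ and $L(\frac12,\pi_E\otimes\chi)\neq0$.
\end{corollary}

\end{document}
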